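\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{hypot}[theorem]{Hypothesis}
\newtheorem{open}{Open Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LA}{\mathsf{LA}}
\newcommand{\LCS}{\mathsf{LCS}}
\newcommand{\BPSETH}{\textsf{BP-SETH}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\lx}{\mathtt{x}}
\newcommand{\ly}{\mathtt{y}}
\newcommand{\Left}{\mathsf{Left}}
\newcommand{\Right}{\mathsf{Right}}
\newcommand{\npair}{n_{\mathrm{pair}}}
\newcommand{\nbad}{n_{\mathrm{bad}}}
\newcommand{\nun}{n_{\mathrm{un}}}
\newcommand{\nacc}{n_{\mathrm{acc}}}
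\newcommand{\OPT}{\mathrm{OPT}}

\title{Tight Time--Approximation Bounds for Local Sequence Alignment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the fine-grained complexity of approximating the local alignment (Smith--Waterman) score of two strings. Assume the Strong Exponential Time Hypothesis for branching programs (\BPSETH). Then for every constant $\gamma\in[0,1)$, the time needed for an $n^{\gamma}$-approximation on strings of length $n$ is $n^{2-\gamma\pm o(1)}$. The upper bound is a simple sampling algorithm. The lower bound is our main contribution. To our knowledge, not even a $1.01$-approximation in near-linear time had been ruled out.

The lower bound is robust in three ways.
\begin{itemize}
\item It holds for \emph{every} fixed scoring scheme with affine gap penalties that rewards matches and penalizes mismatches on some four letters. This covers the usual DNA schemes and BLOSUM62.
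\item It holds for distinguishing a long alignment with \emph{constant score per column} from the absence of any alignment of score above $n^{o(1)}$.
\item It holds for \emph{indexing}. After any polynomial-time preprocessing of a database of length $n$, an $\alpha$-approximation for a query of length $m$ still needs time $(nm/\alpha)^{1-o(1)}$.
\end{itemize}

The proof simulates an interactive proof by an alignment. Every choice of the prover is encoded as the offset between the two strings, so neither string has to list the prover's options.
\end{abstract}

\section{Introduction}

\emph{Local alignment} is the basic task of biological sequence comparison. Given strings $X$ and $Y$, one seeks a substring of each such that the two align with the highest score. Matches earn points, while mismatches and gaps lose points. Dynamic programming~\cite{SW81,Got82} finds the optimum $\LA(X,Y)$ in time $O(|X||Y|)$. This is too slow for large databases, so practice relies on heuristics such as BLAST~\cite{BLAST}, which have no worst-case guarantee.

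Fine-grained complexity explains why exact algorithms are slow: Abboud, Vassilevska Williams and Weimann~\cite{AVW14} proved quadratic conditional lower bounds for local alignment. Their bounds leave room for a fast algorithm that is always nearly optimal. For \emph{global} alignment such algorithms do exist. Exact edit distance is hard~\cite{BI15,AHVW16}, yet after a long line of work (see~\cite{MR26}) a $(1+\eps)$-approximation in time $n^{1+o(1)}$ has been announced~\cite{OAIedit}. This raises two questions about the local problem.
\begin{enumerate}
\item \textbf{Can the score be approximated quickly?} In other words, is there a BLAST with a provable guarantee?
\item \textbf{Can an index help?} A database is preprocessed once and queried many times.
\end{enumerate}
We answer both, up to $n^{o(1)}$ factors in the running time.

\subsection{A Tight Trade-off for Approximate Local Alignment}

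\begin{theorem}[Informal]\label{thm:informal}
Assume \BPSETH. For any standard scoring scheme and any constant $\gamma\in[0,1)$, the randomized time complexity of $n^\gamma$-approximating the local alignment score of two strings of length $n$ is $n^{2-\gamma\pm o(1)}$.
\end{theorem}

In particular, a constant-factor approximation needs essentially quadratic time. An algorithm running in almost-linear time cannot even achieve the ratio $n^{0.99}$.

\subsection{Techniques: Interactive Proofs and Offsets}

\paragraph*{Overview of the Reduction.}
We start from a branching program $P$ whose input is split between Alice and Bob. Each player turns an input into a string of length $n^{o(1)}$, called a \emph{frame}. If $P$ accepts, the two frames align with a score proportional to their length. If $P$ rejects all pairs of inputs, then no concatenations of frames have a positive global alignment score.

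Concatenating one frame per input would give a gap of only $n^{o(1)}$, since one solution yields one good pair of frames. Repeating each frame $\ell$ times multiplies the gap by $\ell$, but proves only the lower bound $n^2/\ell^2$. To reach $n^2/\ell$, we number the repetitions and let $P$ read a further $\log\ell$ variables from the \emph{difference} of the two numbers. This difference is constant along a diagonal. So each of the $\ell$ diagonals tests a different assignment, and tests it $\ell$ times.

\paragraph*{Interactive Proofs with a Secret-Shared Prover.}
The frames simulate an interactive proof for $P$, which supplies the constant gap per column. Abboud and Rubinstein~\cite{AR18} showed how the longest common subsequence ($\LCS$) can simulate such a proof, and Chen et al.~\cite{CGL19} applied this to branching programs. There, one string lists all possible messages of the prover and the subsequence skips all but one. Almost everything is skipped, which a fixed gap penalty does not allow.

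We encode the prover's messages by offsets instead. In each round, each string runs through many blocks numbered by a counter. The prover sends $0$ by aligning block $c$ with block $c$, and sends $1$ by aligning block $c$ with block $c+1$. Either choice wastes at most one block. The price is that each string knows only its own counter, which is an additive share of the message. We therefore end the protocol with a linear PCP~\cite{ALMSS98}, whose queries can be answered on shares, as in~\cite{BBCGI19}. The verdict then depends on just four bits from each player.

\paragraph*{Handling an Arbitrary Scoring Scheme.}
The four bits are written into constant-size \emph{cells}. A cell is padded with mismatching letters, so that an accepting pair of cells scores slightly above zero and a rejecting pair far below zero. Two letters carry the data and two provide the padding. A weighting of the letters turns the score into a fixed total minus a sum of nonnegative costs, which lets us analyze all scoring schemes at once.

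\subsection*{Our Results in Detail}
\subsection{The Algorithm and the Lower Bound}

A scoring scheme is \emph{admissible} if there are four letters among which every match has positive score and every mismatch has negative score. The \emph{density} of an alignment is its score divided by its number of columns. Section~\ref{sec:prelim} has the formal definitions.

\begin{theorem}\label{thm:alg}
For every fixed scoring scheme and every $\alpha\ge1$, a randomized algorithm computes an $\alpha$-approximation to $\LA(X,Y)$ in expected time $O(nm\log(2m)/\alpha+n+m)$, where $n=|X|$ and $m=|Y|$.
\end{theorem}

We state the lower bound for data structures. It applies in particular to algorithms that do no preprocessing.

\begin{theorem}\label{thm:main}
Assume \BPSETH. For every admissible scoring scheme there is a constant $\eps>0$ such that the following holds for all constants $\beta>0$ and $0<\delta<\gamma<\min\{1,\beta\}$. No randomized algorithm can preprocess a string $X$ of length at most $n$ in polynomial time and then, given a string $Y$ of length at most $n^\beta$, distinguish the following cases in time $O(n^{1+\beta-\gamma-\delta})$:
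\begin{itemize}
\item \textbf{Completeness:} some local alignment of $X$ and $Y$ has score at least $n^\gamma$ and density at least $\eps$;
\item \textbf{Soundness:} $\LA(X,Y)\le n^{\delta}$.
\end{itemize}
\end{theorem}

\begin{cor}\label{cor:approx}
Assume \BPSETH, and fix an admissible scoring scheme and constants $\beta,\delta>0$ and $0\le\gamma<\min\{1,\beta\}$. Even after polynomial-time preprocessing of $X$, no randomized algorithm computes an $n^\gamma$-approximation to $\LA(X,Y)$, for $|X|\le n$ and $|Y|\le n^\beta$, in time $O(n^{1+\beta-\gamma-\delta})$.
\end{cor}

Theorem~\ref{thm:alg} matches this bound for all $\beta$ and $\gamma$, without any preprocessing. The case $\beta=1$ is Theorem~\ref{thm:informal}.

\subsection{The Complexity Assumption}

\begin{hypot}[\BPSETH; cf.~\cite{AHVW16,CGL19}]\label{hyp}
For all $\delta,\eta>0$, no randomized algorithm decides in time $O(2^{(1-\delta)v})$ whether a nondeterministic branching program with $v$ variables and size at most $2^{v^\eta}$ is satisfiable.
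\end{hypot}

The hypothesis follows from the same statement for polynomial-size Boolean formulas, and hence from the statement for polynomial-size CNF formulas of unbounded width. The recent refutations of ETH and SETH~\cite{OAIeth} concern CNF formulas of bounded width (see~\cite{MIT26,KPSXZ26} for what remains open). As far as we know, they do not affect Hypothesis~\ref{hyp}. We use no sparsification lemma.

\subsection{Discussion and Open Problems}

Our results concern worst-case inputs, and the constant $\eps$ in Theorem~\ref{thm:main} is tiny. We have not tried to optimize it.

\begin{open}
For a given scoring scheme, what is the largest density for which Theorem~\ref{thm:main} holds?
\end{open}

We also use four letters, and we need randomness in the algorithm.

\begin{open}
What is the trade-off for binary strings? What is it for deterministic algorithms?
\end{open}

\subsection{Related Works}

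\subsubsection{Local Alignment}
The closest earlier result is the exact lower bound of~\cite{AVW14}. Exact algorithms are known to save a logarithmic factor~\cite{CLZ03}. Exact lower bounds for global alignment with general costs appear in~\cite{BK15}. Chao et al.~\cite{CLGW26} recently proved indexing lower bounds for a time-series variant of the Smith--Waterman score. For the longest common substring with $k$ mismatches, which is a different objective, Kociumaka, Radoszewski and Starikovskaya~\cite{KRS19} gave a subquadratic $2$-approximation and conditional hardness of improving that ratio.

\subsubsection{Hardness of Approximation in \textsf{P}}
Abboud, Rubinstein and Williams~\cite{ARW17} introduced distributed PCPs and proved inapproximability of the closest pair under $\LCS$, naming BLAST as a motivation. Rubinstein~\cite{Rub18} obtained a factor $1+\eps$ for the closest pair under edit distance, from the original SETH. Chen et al.~\cite{CGL19} based such results for $\LCS$ on branching programs, and we use their protocol. These works compare whole strings taken from two lists. They do not address signed scores on arbitrary substrings.

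\subsubsection{Origins of the Gadgets}
Creating a multiplicative gap by subtracting a threshold is a familiar trick, discussed in~\cite{ARW17}. Nested shifts of blocks are a known source of hard instances for edit distance~\cite{AK10,AKO10}; see also~\cite{OAIl1}. Our random labels play the role of insertion--deletion codes and synchronization strings~\cite{SZ99,HS17}. An offset carries part of the witness in the lower bounds for compressed strings of~\cite{ABBK17}.

\subsection*{Organization of this Paper}
Section~\ref{sec:prelim} contains definitions and the one result that we quote. Section~\ref{sec:outline} states the properties of the frames, which Sections~\ref{sec:protocol} to~\ref{sec:frames} establish. Section~\ref{sec:lower} derives the lower bounds, and Section~\ref{sec:alg} gives the algorithm.

\section{Preliminaries}\label{sec:prelim}

\subsection{Local Alignment}

\begin{definition}[Scoring Scheme]
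A \emph{scoring scheme} consists of a finite alphabet $\Sigma$, a function $s:\Sigma\times\Sigma\to\mathbb Z$, a gap opening penalty $d\in\mathbb Z_{\ge0}$ and a gap extension penalty $e\in\mathbb Z_{\ge1}$. It is \emph{admissible} if $\Sigma$ has four letters such that $s(p,p)>0$ and $s(p,q)<0$ for all distinct $p,q$ among them.
\end{definition}

Rational scores can be scaled to integers, and $s$ need not be symmetric. For BLOSUM62 one can take the letters W, C, P, D. The scheme is fixed throughout, and constants may depend on it.

\begin{definition}[Local Alignment]
An \emph{alignment} of two strings is a sequence of \emph{columns} of the forms $(p,q)$, $(p,-)$ and $(-,q)$, whose first entries spell the first string and whose second entries spell the second. A \emph{gap} is a maximal run of columns of the form $(\cdot,-)$, or a maximal run of columns of the form $(-,\cdot)$. The \emph{score} is the sum of $s(p,q)$ over the columns $(p,q)$, minus $d+ek$ for every gap of length $k$. A \emph{local alignment} of $X$ and $Y$ is an alignment of a substring of $X$ with a substring of $Y$, both possibly empty. Its maximum score is $\LA(X,Y)$.
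\end{definition}

The score of a concatenation of alignments is at least the sum of their scores, because gaps can only merge. An \emph{$\alpha$-approximation} is a number between $\LA(X,Y)/\alpha$ and $\LA(X,Y)$. A randomized algorithm or data structure must be correct with probability at least $2/3$ on each fixed input.

\subsection{Branching Programs and Interactive Proofs}

A \emph{nondeterministic branching program} is a layered directed graph with a start node and an accepting node. Each layer is associated with an input variable, and each edge leaving the layer is labeled $0$ or $1$. An input is accepted if some path from the start node to the accepting node uses only edges whose labels agree with the input. We let the \emph{size} bound the numbers of nodes, edges and variables.

The following is the protocol for $\mathsf{IP}=\mathsf{PSPACE}$~\cite{LFKN92,Sha92} in the communication setting of Aaronson and Wigderson~\cite{AW09}.

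\begin{theorem}[{\cite[Theorem 5.5 and its proof]{CGL19}}]\label{thm:ip}
Let $P$ be a nondeterministic branching program of size $S$ whose input is split into Alice's part $a$ and Bob's part $b$. There is a public-coin interactive protocol in which Merlin's messages $\zeta$ and the coins $\chi$ have total length $\polylog(S)$, and the verdict is
\[
C\bigl(\zeta,\chi,E_A(a,\chi),E_B(b,\chi)\bigr).
\]
Here $C$ is a Boolean circuit of size $\polylog(S)$. The circuit and the strings $E_A(a,\chi)$ and $E_B(b,\chi)$ are computable from their arguments and $P$ in time $2^{\polylog(S)}$. If $P$ accepts $(a,b)$, then Merlin can make $C$ accept with probability $1$. Otherwise $C$ accepts with probability at most $1/2$, whatever Merlin does.
\end{theorem}

In that proof, $E_A$ and $E_B$ are the values of the multilinear extensions of Alice's and Bob's tensors at a point determined by the coins. The circuit $C$ performs the verifier's field arithmetic.

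\section{Frames and an Outline of the Reduction}\label{sec:outline}

Most of the paper is devoted to the following theorem.

\begin{theorem}[Frames]\label{thm:frames}
For every admissible scoring scheme there is a constant $L$ with the following property. Given a nondeterministic branching program $P$ of size $S$ on inputs $(a,b)$, one can compute a number $F=2^{\polylog(S)}$ and randomly choose maps $a\mapsto\mathcal X(a)$ and $b\mapsto\mathcal Y(b)$ to strings of length at most $LF$. Choosing the maps and evaluating them take time $2^{\polylog(S)}$. They satisfy:
\begin{itemize}
\item \textbf{Completeness:} If $P$ accepts $(a,b)$, then $\mathcal X(a)$ and $\mathcal Y(b)$ have an alignment of score at least $F$.
\item \textbf{Soundness:} With probability at least $0.99$, the following holds for all sequences $a_1,\dots,a_k$ and $b_1,\dots,b_l$ simultaneously. If $P$ rejects $(a_i,b_j)$ for all $i$ and $j$, then
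\[
\LA\bigl(\mathcal X(a_1)\cdots\mathcal X(a_k),\ \mathcal Y(b_1)\cdots\mathcal Y(b_l)\bigr)\le 4(d+eLF).
\]
\end{itemize}
\end{theorem}

The proof has three steps.
\begin{itemize}
\item \textbf{Protocol (Section~\ref{sec:protocol}).} We make the verifier of Theorem~\ref{thm:ip} work on additive shares of Merlin's messages.
\item \textbf{Cells (Section~\ref{sec:cells}).} We reduce from a clean matching problem on sequences of labeled cells. The rest of the argument sees the scoring scheme only through this step.
\item \textbf{Frames (Section~\ref{sec:frames}).} We arrange the cells so that a nearly perfect matching yields a strategy for Merlin.
\end{itemize}

\section{A Protocol with a Secret-Shared Prover}\label{sec:protocol}

Let
\[
G=\{(0,\,p,\,q,\,pq): p,q\in\F_2\}\subseteq\F_2^4 .
\]
A \emph{strategy} is a map $z:\{0,1,2,3\}^t\to\F_2^t$ such that $z_i(r)$ depends only on $r_1,\dots,r_{i-1}$.

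\begin{lemma}\label{lem:shared}
Let $P$ be as in Theorem~\ref{thm:ip}. There are $t=\polylog(S)$ and maps $f_a,g_b:\F_2^t\times\{0,1,2,3\}^t\to\F_2^4$, computable in time $2^{\polylog(S)}$ from $a$ and from $b$ respectively, such that:
\begin{enumerate}
\item The sum $f_a(c,r)+g_b(c',r)$ depends on $c$ and $c'$ only through $c+c'$. We denote it by $V_{a,b}(c+c',r)$.
\item If $P$ accepts $(a,b)$, then some strategy $z$ has $V_{a,b}(z(r),r)\in G$ for all $r$.
\item If $P$ rejects $(a,b)$, then every strategy $z$ has $V_{a,b}(z(r),r)\notin G$ for at least a $1/8$ fraction of all $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
We add one exchange to the protocol of Theorem~\ref{thm:ip}, using the linear PCP of~\cite{ALMSS98}.

\paragraph{The Last Exchange.}
Suppose that $C$ has AND and NOT gates and $k$ wires, including its inputs. Merlin sends a vector $w\in\F_2^k$ and a matrix $W\in\F_2^{k\times k}$. He claims that $w$ lists the wire values and that $W=ww^{\mathsf T}$. Consider the following equations:
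\begin{itemize}
\item each input wire equals the corresponding bit of $\zeta$, $\chi$, $E_A(a,\chi)$ or $E_B(b,\chi)$;
\item $w_l=W_{ij}$ for each AND gate with inputs $i,j$ and output $l$;
\item $w_l=1+w_i$ for each NOT gate with input $i$ and output $l$;
\item the output wire equals $1$.
\end{itemize}
Each equation can be written as
\[
(\text{a fixed linear form in }\zeta,w,W)+(\text{a bit determined by }a,\chi)+(\text{a bit determined by }b,\chi)=0 .
\]
The verifier draws a uniformly random subset of the equations and uniformly random $\xi,\xi'\in\F_2^k$. It computes
\[
V=\bigl(\text{sum of the chosen left-hand sides},\ \xi^{\mathsf T}w,\ \xi'^{\mathsf T}w,\ \xi^{\mathsf T}W\xi'\bigr)
\]
and accepts if $V\in G$.

If $C$ accepts and Merlin's last message is honest, then $V\in G$. Suppose that $C$ rejects. If $W\ne ww^{\mathsf T}$, then $\xi^{\mathsf T}(W-ww^{\mathsf T})\xi'\neq0$ with probability at least $1/4$. If $W=ww^{\mathsf T}$, then some equation fails, and the first coordinate of $V$ is $1$ with probability $1/2$. So when $P$ rejects, the new verifier rejects with probability at least $\frac12\cdot\frac14=\frac18$.

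\paragraph{Sharing.}
Insert ignored bits and ignored coins so that the protocol has $t=\polylog(S)$ rounds. In round $i$, Merlin sends one bit $z_i$, and then $r_i\in\{0,1,2,3\}$ is drawn. This changes neither completeness nor soundness. By construction,
\[
V=\Phi_r(z)+\phi_A(a,r)+\phi_B(b,r),
\]
where $\Phi_r:\F_2^t\to\F_2^4$ is linear and does not depend on $a$ or $b$. Set $f_a(c,r)=\Phi_r(c)+\phi_A(a,r)$ and $g_b(c',r)=\Phi_r(c')+\phi_B(b,r)$.
\end{proof}

\section{Cells}\label{sec:cells}

Let $\Gamma$ be a set of $2^{400}$ \emph{labels}. A \emph{cell} is a pair consisting of a label in $\Gamma$ and a \emph{value} in $\F_2^4$.

\begin{definition}[Matching]
Let $\mathbf A$ and $\mathbf B$ be sequences of cells, held by Alice and Bob. A \emph{matching} is an order-preserving bijection between some cells of $\mathbf A$ and some cells of $\mathbf B$, in which paired cells have equal labels. A pair is \emph{good} if its two values sum to an element of $G$, and \emph{bad} otherwise. We write $\npair$ for the number of pairs, $\nbad$ for the number of bad pairs, and $\nun$ for the number of unmatched cells in $\mathbf A$ and $\mathbf B$ together.
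\end{definition}

\begin{lemma}\label{lem:cells}
For every admissible scoring scheme there are constants $K,L\ge1$ and two encodings of cells by strings of length at most $L$, one for each player, with the following properties. Let $X$ and $Y$ be the cell-by-cell encodings of $\mathbf A$ and $\mathbf B$.
\begin{enumerate}
\item For every matching with no bad pair, $X$ and $Y$ have an alignment of score at least
\[
4\npair-(d+eL)\nun .
\]
\item For every alignment of $X$ and $Y$, there is a matching such that the score of the alignment is at most
\[
K\left(\npair/16-\nbad-5\nun\right).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Among the four letters given by admissibility, choose an ordered pair $(\lx,\ly)$ of distinct letters that maximizes $s(\lx,\ly)$. Name the other two letters $0$ and $1$, and call them \emph{binary}. Alice uses the letters $0,1,\lx$, and Bob uses $0,1,\ly$.

\paragraph{Weights and Constants.}
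Let $\mu=\min\{e,-s(\lx,\ly)/2\}$. Then $2\mu$ is a positive integer. Define
\[
\wt(0)=s(0,0)/2,\qquad \wt(1)=s(1,1)/2,\qquad \wt(\lx)=\wt(\ly)=-\mu,
\]
and let the weight of a string be the sum of the weights of its letters. Put
\[
\rho=5d+4,\qquad K=16(\rho+2\mu),\qquad \omega=2K\bigl(e+s(1,1)\bigr),\qquad R=2\omega+10K .
\]

\paragraph{Marker Gadgets.}
The \emph{markers} are the strings $0\,1^{K+j}\,0$ for $1\le j\le 2R|\Gamma|$. Give each label $\lambda$ its own $2R$ markers. Let $\Left_\lambda$ be the concatenation of $R$ of them, and let $\Right_\lambda$ be the concatenation of the other $R$.

\paragraph{Value Gadgets.}
Write $17$ copies of $0^K$ in a row. Index the $16$ slots between them by the elements of $\F_2^4$. For $g\in\F_2^4$, obtain $Q(g)$ by inserting $1^K$ into slot $g$. For $f\in\F_2^4$, obtain $T(f)$ by inserting $1^K$ into each of the four slots $g$ with $f+g\in G$.

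If $f+g\in G$, then deleting three runs $1^K$ from $T(f)$ gives $Q(g)$. On the other hand,
\begin{equation}\label{eq:value}
f+g\notin G\quad\Longrightarrow\quad \LCS(T(f),Q(g))\le|Q(g)|-K .
\end{equation}
Indeed, a common subsequence that uses no $1$ misses $K$ letters of $Q(g)$. Otherwise it pairs a $1$ in slot $g$ of $Q(g)$ with a $1$ in a different slot of $T(f)$. On one side of this pair, $T(f)$ has at least $K$ fewer zeros than $Q(g)$, so $K$ zeros of $Q(g)$ are missed.

\paragraph{Cell Gadgets.}
Alice encodes the cell $(\lambda,f)$, and Bob encodes the cell $(\lambda,g)$, as
\[
\Left_\lambda\ T(f)\ \Right_\lambda\ \lx^{M_\lambda}
\qquad\text{and}\qquad
\Left_\lambda\ Q(g)\ \Right_\lambda\ \ly^{M_\lambda}.
\]
We choose the integer $M_\lambda$ so that
\[
\rho_\lambda:=2\wt\bigl(\Left_\lambda\,Q(g)\,\Right_\lambda\,\ly^{M_\lambda}\bigr)-3Ke
\qquad\text{satisfies}\qquad \rho\le\rho_\lambda<\rho+2\mu=K/16 .
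\]
The quantity $\rho_\lambda$ does not depend on $g$. It is at least $2RK-3Ke\ge\rho$ for $M_\lambda=0$, and it drops by $2\mu$ with each increment of $M_\lambda$. So a suitable $M_\lambda\ge0$ exists.

Bob's encoding has weight $(\rho_\lambda+3Ke)/2$, and the weight of Alice's is larger by $3K\wt(1)$. Both are at most $\omega$. Let $L$ be the maximum length of an encoding. From now on we identify cells with their encodings.

\paragraph{Proof of Item 1.}
In a good pair, align the binary parts using three gaps of length $K$ and exact matches elsewhere. Align $\lx^{M_\lambda}$ with $\ly^{M_\lambda}$ by mismatches if $-s(\lx,\ly)\le2e$, and by two gaps otherwise. This last part scores at least $-2\mu M_\lambda-2d$. Hence the pair scores at least $\rho_\lambda-5d\ge4$. Cover each unmatched cell by one gap, which costs at most $d+eL$.

\paragraph{Costs.}
We turn to Item 2. Fix an alignment of $X$ and $Y$. Ignoring the opening penalty can only raise its score, so we ignore it from here on (the constants above stay as they are). The score then equals $\wt(X)+\wt(Y)$ minus the total \emph{cost} of the columns, where
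\[
\operatorname{cost}(p,q)=\wt(p)+\wt(q)-s(p,q),\qquad \operatorname{cost}(p,-)=\operatorname{cost}(-,p)=\wt(p)+e .
\]
Call a column \emph{faulty} if it contains a binary letter and is neither $(0,0)$ nor $(1,1)$.

Every column has nonnegative cost, and every faulty column has cost at least $1$. For the columns $(\lx,\ly)$, $(\lx,-)$ and $(-,\ly)$, this follows from the definition of $\mu$. For binary $q$, the choice of $(\lx,\ly)$ gives $-s(\lx,q)\ge-s(\lx,\ly)\ge2\mu$. So $\operatorname{cost}(\lx,q)\ge\mu+1/2\ge1$, and the same holds for $(q,\ly)$. The remaining cases are immediate.

\paragraph{The Matching.}
The \emph{span} of a substring of $X$ or $Y$ consists of all columns from the one containing its first letter to the one containing its last letter. An occurrence of a marker is \emph{intact} if its span has no faulty column.

The letters of an intact marker are aligned with an identical string that is contiguous once all $\lx$'s and $\ly$'s are erased. After this erasure, runs of more than $K$ ones still occur only inside markers. So an intact marker is aligned letter by letter with an occurrence of the same marker in the other string. We call the two occurrences \emph{twins}.

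Call a cell $A$ of Alice and a cell $B$ of Bob \emph{linked} if their $\Left$ parts contain a pair of twins and their $\Right$ parts also contain a pair of twins. Linked cells have equal labels. Pairs of twins cannot cross. Therefore each cell is linked to at most one other, and the links preserve order. The linked pairs form our matching.

\paragraph{Unlinked Cells.}
We claim that the span of an unlinked cell $A$ contains at least $R$ faulty columns. The argument is the same for both players.

If no marker in the $\Left$ part of $A$ is intact, then each of these $R$ markers has a faulty column in its span, and their spans are disjoint. The same applies to the $\Right$ part.

Otherwise, a $\Left$ marker of $A$ has a twin in some cell $B$, and a $\Right$ marker of $A$ has a twin in some cell $B'$. Since $A$ is unlinked, $B'$ comes strictly after $B$. The $R$ markers in the $\Right$ part of $B$ then lie between these two twins, and so their spans lie inside the span of $A$. If one of them were intact, its twin would lie in $A$, and $A$ would be linked to $B$. So none is intact, and the claim follows.

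\paragraph{Linked Cells.}
Let $A=(\lambda,f)$ and $B=(\lambda,g)$ be linked. Fix a pair of $\Left$ twins and a pair of $\Right$ twins. The \emph{core} of the link consists of the columns from the first pair through the second. It aligns $Z_1T(f)Z_2$ with $Z_1Q(g)Z_2$, for some binary strings $Z_1$ and $Z_2$.

Let $j$ be the number of letters of $Z_1Q(g)Z_2$ that are not aligned with an equal letter. Common prefixes and suffixes contribute their full length to the $\LCS$. So by~\eqref{eq:value}, we have $j\ge K$ if the pair is bad.

The score of the core is the sum of $s(p,q)+2e$ over its columns $(p,q)$, minus $e$ times the total length of the two strings. A letter $q$ of Bob contributes $s(q,q)+2e$ to this sum if it is aligned with an equal letter, and at least $1$ less otherwise. Alice's string is longer by $3K$. Thus the core has score at most $2\wt(Z_1Q(g)Z_2)-3Ke-j$, and its cost is at least $3K\wt(1)+3Ke+j$. Consequently,
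\[
\wt(A)+\wt(B)-\operatorname{cost}(\text{core})\ \le\ 2\wt(B)-3Ke-j\ =\ \rho_\lambda-j .
\]

\paragraph{Summing Up.}
Each column lies in the span of at most one cell of each player. Hence the cores are disjoint from each other and from the spans of the unlinked cells. The columns outside the cores have total cost at least $R\nun/2$. The score is therefore at most
\[
\tfrac{K}{16}\npair-K\nbad+(\omega-R/2)\nun .
\]
Since $\omega-R/2=-5K$, this proves Item 2.
\end{proof}

\section{Constructing the Frames}\label{sec:frames}

In this section we prove Theorem~\ref{thm:frames}. Take $t,f_a,g_b$ from Lemma~\ref{lem:shared} and $K,L$ from Lemma~\ref{lem:cells}. Put
\[
H=2(d+eL)t,\qquad \Lambda=96t,\qquad F=\Lambda(4H)^t=2^{\polylog(S)} .
\]
Choose a uniformly random function $h:\{0,1,2,3\}^t\times\{1,\dots,\Lambda\}\to\Gamma$. This is the only random step.

A frame is a sequence of $F$ cells. They are indexed, in lexicographic order, by the tuples
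\[
(c_1,r_1,c_2,r_2,\dots,c_t,r_t,k),\qquad c_i\in\{0,\dots,H-1\},\quad r_i\in\{0,1,2,3\},\quad k\in\{1,\dots,\Lambda\}.
\]
We abbreviate such a tuple by $(c,r,k)$. We call $c$ the \emph{counters} and $(r,k)$ the \emph{address} of the cell. The cell has label $h(r,k)$. Its value is $f_a(c\bmod2,r)$ in Alice's frame $\mathbf A(a)$, and $g_b(c\bmod 2,r)$ in Bob's frame $\mathbf B(b)$. The strings $\mathcal X(a)$ and $\mathcal Y(b)$ are the encodings of these frames. They have the required length and can be computed in the required time.

\subsection{Completeness}

\begin{lemma}\label{lem:complete}
If $P$ accepts $(a,b)$, then $\mathcal X(a)$ and $\mathcal Y(b)$ have an alignment of score at least $F$.
\end{lemma}

\begin{proof}
Let $z$ be the strategy from Item 2 of Lemma~\ref{lem:shared}, with its values read as integers $0$ and $1$. Pair Alice's cell $(c,r,k)$ with Bob's cell $(c+z(r),r,k)$ whenever all the counters in $c+z(r)$ are less than $H$.

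This map preserves order. Suppose that two tuples first differ in $c_i$ or in $r_i$. Then they agree on $r_1,\dots,r_{i-1}$, and hence on $z_1,\dots,z_i$. So their images first differ in the same coordinate and in the same direction. Tuples that differ only in $k$ are shifted identically.

Paired cells have equal labels, and their values sum to $V_{a,b}(z(r),r)\in G$. An unmatched cell of Alice has some counter equal to $H-1$. So each player has at most $tF/H$ unmatched cells. This gives $\npair\ge F/2$ and $(d+eL)\nun\le F$. By Item 1 of Lemma~\ref{lem:cells}, the score is at least $2F-F=F$.
\end{proof}

\subsection{Soundness}

A \emph{tile} consists of the $\Lambda$ consecutive cells of a frame that share $c$ and $r$. A pair in a matching is \emph{accidental} if its two cells have different addresses.

\begin{lemma}\label{lem:labels}
With probability at least $0.99$ over $h$, every matching between one tile and a concatenation of three tiles has fewer than $\Lambda/48$ accidental pairs.
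\end{lemma}

\begin{proof}
Note that $\Lambda/48=2t$. The addresses and labels in a tile depend only on its vector $r$. There are $2^{8t}$ choices for the four vectors. An order-preserving bijection is determined by its domain and its image, so there are at most $2^{4\Lambda}=2^{384t}$ of them.

Fix the vectors and a bijection with $2t$ pairs, each joining two different addresses. Regard the pairs as edges of a graph on the set of addresses. The graph has no loops. It has at least $2t$ non-isolated vertices, because the addresses within one tile are distinct. So it contains a forest with $t$ edges. The labels agree along all edges of this forest with probability $|\Gamma|^{-t}=2^{-400t}$. By a union bound, the lemma fails with probability at most $2^{-8t}<0.01$.
\end{proof}

\begin{lemma}\label{lem:sound}
Suppose that $h$ satisfies the conclusion of Lemma~\ref{lem:labels}. Let $\mathbf A$ be a concatenation of frames $\mathbf A(a_i)$, with $N$ cells in total. Let $\mathbf B$ be a nonempty concatenation of frames $\mathbf B(b_j)$. If $P$ rejects every pair $(a_i,b_j)$, then every matching between $\mathbf A$ and $\mathbf B$ satisfies
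\[
\nbad+5\nun\ge N/16 .
\]
\end{lemma}

\begin{proof}
Let $u_A$ and $u_B$ be the numbers of unmatched cells in $\mathbf A$ and $\mathbf B$, so that $\nun=u_A+u_B$. We delete pairs in two steps and then read off strategies for Merlin.

\paragraph{Deleting Accidental Pairs.}
Call a tile of Alice \emph{stretched} if the partners of its cells do not fit into $2\Lambda$ consecutive cells of $\mathbf B$. The interval from its first partner to its last then contains more than $\Lambda$ unmatched cells. These intervals are disjoint for different tiles. So the stretched tiles have at most $u_B$ cells in total.

The partners of any other tile lie in three consecutive tiles, and Lemma~\ref{lem:labels} applies. Hence the number of accidental pairs is
\[
\nacc\le u_B+N/48 .
\]
Delete them. Now $\mathbf B$ has $u_B+\nacc$ unmatched cells, and paired cells have equal addresses.

\paragraph{Deleting Split Nodes.}
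For $1\le i\le t$, a \emph{node of level $i$} is the set of cells of one frame that share a prefix $(c_1,r_1,\dots,c_{i-1},r_{i-1},c_i)$. The nodes of level $i$ partition $\mathbf A$ and $\mathbf B$ into intervals of a common length $F_i$. Within such a node, $r_i$ determines the quarter in which a cell lies.

Call a node of Alice \emph{split} if the partners of its cells meet two different nodes of Bob of the same level. Consider a split node of level $i$. Choose two of its cells, at positions $p_1<p_2$, whose partners, at positions $q_1<q_2$, lie in different nodes of level $i$. Paired cells agree on $r_i$. So the offset of $p_1$ within its node differs from that of $q_1$ by less than $F_i/4$, and likewise for $p_2$ and $q_2$. The nodes containing $q_1$ and $q_2$ start at least $F_i$ apart. Therefore
\[
q_2-q_1>p_2-p_1+F_i/2 .
\]
Every matched cell between $q_1$ and $q_2$ has its partner between $p_1$ and $p_2$. So more than $F_i/2$ cells between $q_1$ and $q_2$ are unmatched.

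Any two nodes of Alice are nested or disjoint. Thus the maximal split nodes, taken over all levels, are disjoint. Since the matching preserves order, their intervals $(q_1,q_2)$ are disjoint too. It follows that the split nodes together cover at most $2(u_B+\nacc)$ cells.

Delete all pairs that involve these cells. The number of unmatched cells in $\mathbf A$ is now at most
\begin{equation}\label{eq:left}
u_A+\nacc+2(u_B+\nacc)\ \le\ 5\nun+N/16 .
\end{equation}
Moreover, if a node $\nu$ of Alice still contains a matched cell, then all its partners lie in a single node $\nu^*$ of Bob of the same level.

\paragraph{Extracting Strategies.}
Fix a frame $\mathbf A(a)$ in $\mathbf A$, counters $c$, and an index $k$. Consider the group of $4^t$ cells $(c,r,k)$ of this frame, one for each $r$. We claim that at least $1/8$ of them are unmatched or belong to bad pairs.

We may assume that some cell of the group is matched. The whole group lies in one node of level $1$, so all its partners lie in one frame $\mathbf B(b)$.

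We define a strategy $z$. Given $r_1,\dots,r_{i-1}$, let $\nu$ be the node with prefix $(c_1,r_1,\dots,r_{i-1},c_i)$. If $\nu$ contains a matched cell, let $c_i'$ be the last counter in the prefix of $\nu^*$, and set $z_i=(c_i+c_i')\bmod2$. Otherwise set $z_i=0$. As $c$ is fixed, $z_i$ depends only on $r_1,\dots,r_{i-1}$.

If the cell $(c,r,k)$ is matched, then its partner is a cell $(c',r,k)$ of $\mathbf B(b)$ with $c+c'\equiv z(r)\pmod 2$. The two values therefore sum to $V_{a,b}(z(r),r)$. Since $P$ rejects $(a,b)$, the claim follows from Item 3 of Lemma~\ref{lem:shared}.

The groups partition $\mathbf A$, and deleting pairs creates no bad pair. Summing the claim over all groups and using~\eqref{eq:left}, we get $\nbad+5\nun+N/16\ge N/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frames}]
Completeness is Lemma~\ref{lem:complete}. For soundness, suppose that $h$ satisfies the conclusion of Lemma~\ref{lem:labels}. Take a local alignment of positive score; both of its substrings are nonempty. Extend each substring in both directions to a concatenation of whole frames, and cover the new letters by at most four gaps. This lowers the score by at most $4(d+eLF)$.

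Let $N$ be the number of Alice's cells in the extended alignment. By Item 2 of Lemma~\ref{lem:cells} and by Lemma~\ref{lem:sound}, its score is at most $K(\npair/16-N/16)\le0$. So the original score was at most $4(d+eLF)$.
\end{proof}

\section{Hardness of Approximation and Indexing}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eps=1/(2L)$, with $L$ from Theorem~\ref{thm:frames}. Suppose that the data structure exists and has preprocessing time $O(n^{\kappa})$, where $\kappa\ge1$. It remains valid if $\delta$ is decreased, so we may assume that $\gamma+\delta<\min\{1,\beta\}$. Put $\gamma'=\gamma+\delta/2$.

Let $P$ be a nondeterministic branching program with $v$ variables and size $S\le2^{v^\eta}$. We choose the constant $\eta>0$ so small that the $\polylog(S)$ terms below are $o(v)$. Put $\theta=v/(\kappa+\beta+2)$. Split the input of $P$ into four parts $(a,\tau,b,u)$ with
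\[
|a|=\lceil(1-\gamma')\theta\rceil,\qquad |\tau|=\lceil\gamma'\theta\rceil,\qquad |b|=\lceil(\beta-\gamma')\theta\rceil .
\]
The remaining part $u$ has at most $v-(1+\beta-\gamma')\theta$ bits. Let $\ell=2^{|\tau|}$, and regard $\tau$ as a residue modulo $\ell$.

\paragraph{Sharing the Offset.}
Define a program $P'$ in which Alice holds $(a,i)$ and Bob holds $(b,u,j)$, where $i$ and $j$ are residues modulo $\ell$:
\[
P'\bigl((a,i),(b,u,j)\bigr)=P\bigl(a,\ (i-j)\bmod\ell,\ b,\ u\bigr).
\]
Whenever $P$ reads a bit of $\tau$, the program $P'$ recomputes it by binary subtraction, keeping a borrow bit. So $P'$ has size $S^{O(1)}$. Apply Theorem~\ref{thm:frames} to $P'$, and note that $F=2^{o(\theta)}$.

\paragraph{The Database and the Queries.}
With products denoting concatenation, let
\[
X=\prod_a\Bigl(\mathcal X(a,0)\,\mathcal X(a,1)\cdots\mathcal X(a,\ell-1)\Bigr)^2,
\qquad
Y_u=\prod_b\ \mathcal Y(b,u,0)\,\mathcal Y(b,u,1)\cdots\mathcal Y(b,u,\ell-1).
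\]
Then $|X|\le2^{\theta+o(\theta)}$ and $|Y_u|\le2^{\beta\theta+o(\theta)}$. Choose $n=2^{\theta+o(\theta)}$ such that $|X|\le n$ and $|Y_u|\le n^\beta$ for all $u$.

\paragraph{Correctness.}
Suppose that $P$ accepts $(a,\tau,b,u)$. The block of $X$ belonging to $a$ is written twice. So it contains the frames $\mathcal X(a,(\tau+j)\bmod\ell)$, for $j=0,\dots,\ell-1$, consecutively. Align the $j$-th of them with $\mathcal Y(b,u,j)$. The program $P'$ accepts all these $\ell$ pairs. We obtain a local alignment of $X$ and $Y_u$ with score at least $\ell F$ and at most $2L\ell F$ columns. Its density is at least $\eps$. For large $v$, its score is at least $2^{\gamma'\theta}\ge n^\gamma$.

Suppose instead that no input ending in $u$ is accepted by $P$. Then $P'$ rejects every pair formed by a frame of $X$ and a frame of $Y_u$. In the soundness event of Theorem~\ref{thm:frames}, we get $\LA(X,Y_u)=O(F)\le n^\delta$ for large $v$.

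We build $O(v)$ independent copies of the data structure for $X$, and answer each query $Y_u$ by majority vote. We declare $P$ satisfiable if some answer indicates the completeness case. This is correct with probability at least $2/3$.

\paragraph{Running Time.}
Preprocessing takes time $2^{\kappa\theta+o(\theta)}\le2^{v-\theta}$. Writing down and answering all the queries takes time
\[
2^{v-(1+\beta-\gamma')\theta}\cdot\Bigl(2^{\beta\theta}+2^{(1+\beta-\gamma-\delta)\theta}\Bigr)\cdot2^{o(\theta)}
\ \le\ 2^{v-\delta\theta/2+o(\theta)},
\]
where we used $1-\gamma'>\delta/2$. Since $\theta=\Omega(v)$, this contradicts Hypothesis~\ref{hyp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
Decrease $\delta$ so that $\gamma+\delta<\min\{1,\beta\}$. An $n^\gamma$-approximation distinguishes $\LA(X,Y)\ge n^{\gamma+\delta/2}$ from $\LA(X,Y)\le n^{\delta/4}$. Apply Theorem~\ref{thm:main} with $\gamma+\delta/2$ and $\delta/4$ in place of $\gamma$ and $\delta$.
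\end{proof}

\begin{remark}
For $\beta<1$, the proof of Theorem~\ref{thm:main} also works with $\gamma'=\beta$ and with $b$ empty. The \emph{entire} query is then aligned in the completeness case, and the queries take total time $2^{v-\min\{\delta,1-\beta\}\theta+o(\theta)}$ if each is answered in time $O(n^{1-\delta})$. So under \BPSETH, no index answers in truly sublinear time whether a query aligns end to end with density $\eps$ or has local alignment score at most $n^\delta$.
\end{remark}

\section{A Matching Algorithm}\label{sec:alg}

An alignment of large score splits into about $\alpha$ pieces, each of which is an $\alpha$-approximation. It is enough to hit one of them.

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $s^*=\max\{1,\max_{p,q}s(p,q)\}$ and $\pi=\min\{1,\,8(1+s^*)/\alpha\}$. For each $w\in\{1,2,4,\dots,2^{\lceil\log_2 m\rceil}\}$, the \emph{windows of scale $w$} are the substrings $Y[jw+1\,..\,(j+2)w]$ with $0\le jw<m$, truncated at the end of $Y$.

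\paragraph{The Algorithm.}
Select each window independently with probability $\pi$. For each selected window, compute its local alignment score with $X$ exactly~\cite{Got82}. Also compute the best score of a single column, from the sets of letters that occur in $X$ and in $Y$. Output the largest value found, or $0$ if none is positive.

There are $O(m)$ windows, and those of one scale have total length at most $2m$. This gives the stated expected time. The output never exceeds $\OPT=\LA(X,Y)$.

\paragraph{Correctness.}
If $0<\OPT\le\alpha$, then some single column scores at least $1\ge\OPT/\alpha$. If $\pi=1$, then a window equal to $Y$ is selected. So assume that $\OPT>\alpha>8(1+s^*)$. Put
\[
\Delta=\OPT/\alpha+s^*\le(1+s^*)\OPT/\alpha,\qquad k=\lfloor\OPT/\Delta\rfloor\ge\frac{\alpha}{2(1+s^*)} .
\]
Consider the scores of the prefixes of an optimal local alignment. They increase only at columns that contain two letters, and by at most $s^*$ at a time. For $j=1,\dots,k$, cut the alignment after the first column at which the prefix score is at least $j\Delta$. The prefix score there is less than $j\Delta+s^*$.

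No cut falls inside a gap. So the $k$ pieces that end at these cuts are local alignments, each of score at least $\Delta-s^*=\OPT/\alpha$. They cover disjoint nonempty intervals of $Y$.

Assign a piece whose interval has length in $(w/2,w]$ to the window of scale $w$ in whose first $w$ positions the interval starts. That window contains the interval, and no window receives more than two pieces. Hence at least $k/2$ windows have local alignment score at least $\OPT/\alpha$ with $X$. The probability that none of them is selected is at most $\exp(-\pi k/2)\le\exp(-2)<1/3$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AW09} S. Aaronson and A. Wigderson. Algebrization: A new barrier in complexity theory. \emph{ACM Trans. Comput. Theory} 1(1), 2009.

\bibitem{ABBK17} A. Abboud, A. Backurs, K. Bringmann and M. K\"unnemann. Fine-grained complexity of analyzing compressed data: Quantifying improvements over decompress-and-solve. \emph{FOCS}, 2017.

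\bibitem{AHVW16} A. Abboud, T. D. Hansen, V. Vassilevska Williams and R. Williams. Simulating branching programs with edit distance and friends. \emph{STOC}, 2016.

\bibitem{AR18} A. Abboud and A. Rubinstein. Fast and deterministic constant factor approximation algorithms for LCS imply new circuit lower bounds. \emph{ITCS}, 2018.

\bibitem{ARW17} A. Abboud, A. Rubinstein and R. Williams. Distributed PCP theorems for hardness of approximation in P. \emph{FOCS}, 2017.

\bibitem{AVW14} A. Abboud, V. Vassilevska Williams and O. Weimann. Consequences of faster alignment of sequences. \emph{ICALP}, 2014.

\bibitem{BLAST} S. F. Altschul, W. Gish, W. Miller, E. W. Myers and D. J. Lipman. Basic local alignment search tool. \emph{J. Mol. Biol.} 215(3), 1990.

\bibitem{AK10} A. Andoni and R. Krauthgamer. The computational hardness of estimating edit distance. \emph{SIAM J. Comput.} 39(6), 2010.

\bibitem{AKO10} A. Andoni, R. Krauthgamer and K. Onak. Polylogarithmic approximation for edit distance and the asymmetric query complexity. \emph{FOCS}, 2010.

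\bibitem{ALMSS98} S. Arora, C. Lund, R. Motwani, M. Sudan and M. Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM} 45(3), 1998.

\bibitem{BI15} A. Backurs and P. Indyk. Edit distance cannot be computed in strongly subquadratic time (unless SETH is false). \emph{STOC}, 2015.

\bibitem{BBCGI19} D. Boneh, E. Boyle, H. Corrigan-Gibbs, N. Gilboa and Y. Ishai. Zero-knowledge proofs on secret-shared data via fully linear PCPs. \emph{CRYPTO}, 2019.

\bibitem{BK15} K. Bringmann and M. K\"unnemann. Quadratic conditional lower bounds for string problems and dynamic time warping. \emph{FOCS}, 2015.

\bibitem{CLGW26} Z. Chao, Z. Li, X. Gao and H. Wang. Elastic subsequence matching: Conditional indexing lower bounds and window normalization. arXiv:2610.12938, 2026.

\bibitem{CGL19} L. Chen, S. Goldwasser, K. Lyu, G. N. Rothblum and A. Rubinstein. Fine-grained complexity meets IP = PSPACE. \emph{SODA}, 2019. Theorem numbers refer to the arXiv version.

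\bibitem{CLZ03} M. Crochemore, G. M. Landau and M. Ziv-Ukelson. A subquadratic sequence alignment algorithm for unrestricted scoring matrices. \emph{SIAM J. Comput.} 32(6), 2003.

\bibitem{Got82} O. Gotoh. An improved algorithm for matching biological sequences. \emph{J. Mol. Biol.} 162(3), 1982.

\bibitem{HS17} B. Haeupler and A. Shahrasbi. Synchronization strings: Codes for insertions and deletions approaching the Singleton bound. \emph{STOC}, 2017.

\bibitem{KRS19} T. Kociumaka, J. Radoszewski and T. Starikovskaya. Longest common substring with approximately $k$ mismatches. \emph{Algorithmica} 81(6), 2019.

\bibitem{KPSXZ26} M. Kundu, F. Panolan, S. Saurabh, J. Xue and M. Zehavi. After ETH: Foundations of subexponential parameterized algorithms. arXiv:2612.03668, 2026.

\bibitem{LFKN92} C. Lund, L. Fortnow, H. Karloff and N. Nisan. Algebraic methods for interactive proof systems. \emph{J. ACM} 39(4), 1992.

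\bibitem{MR26} X. Mao and A. Rubinstein. Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time. arXiv:2603.29702, 2026.

\bibitem{MIT26} MIT Hardness Group, J. Brunner, E. D. Demaine, F. Frei, T. Gomez, M. Hecher, J. Li and J. Lynch. ETH is dead, long live SH. arXiv:2611.02650, 2026.

\bibitem{OAIedit} OpenAI. An almost-linear approximation scheme for edit distance. Preprint, github.com/openai/math, September 2026.

\bibitem{OAIl1} OpenAI. Edit distance in $\ell_1$: Matching bounds up to constants in the exponent. Preprint, github.com/openai/math, September 2026.

\bibitem{OAIeth} OpenAI. The exponential time hypothesis is false. Preprint, github.com/openai/math, October 2026.

\bibitem{Rub18} A. Rubinstein. Hardness of approximate nearest neighbor search. \emph{STOC}, 2018.

\bibitem{SZ99} L. J. Schulman and D. Zuckerman. Asymptotically good codes correcting insertions, deletions, and transpositions. \emph{IEEE Trans. Inf. Theory} 45(7), 1999.

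\bibitem{Sha92} A. Shamir. IP = PSPACE. \emph{J. ACM} 39(4), 1992.

\bibitem{SW81} T. F. Smith and M. S. Waterman. Identification of common molecular subsequences. \emph{J. Mol. Biol.} 147(1), 1981.

\end{thebibliography}

\end{document}
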